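\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Smallest Diameter of Cayley Graphs of\\ Finite Simple Groups of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Babai, Kantor and Lubotzky proved that every non-abelian finite simple group $G$ has a Cayley graph of bounded degree and diameter $O(\log |G|)$. Counting words shows that in degree $d$ the diameter is at least $\log_{d-1}|G|-O(1)$. In this paper, we determine the best constant for all simple groups of large rank. For every fixed $d\geq 3$, each alternating group and each classical simple group has a Cayley graph of degree $d$ and diameter $(1+o(1))\log_{d-1}|G|$ as the rank tends to infinity, uniformly in the field. The same holds for the symmetric groups. Our method comes from the study of permutations of low Carlitz rank, where a word in the inverse function is described as a M\"obius transformation corrected at its poles. We prescribe the poles one at a time, using continued fractions of almost the shortest possible length.
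\end{abstract}

\section{Introduction}

Let $G$ be a finite group and let $S=S^{-1}$ be a generating set with $d\geq3$ elements. The diameter $\diam(G,S)$ of the Cayley graph is the least $D$ such that every element of $G$ is a product of at most $D$ elements of $S$. Counting reduced words gives the Moore bound
\begin{equation}\label{moore}
\diam(G,S)\geq \log_{d-1}(|G|/3).
\end{equation}
Random $d$-regular graphs attain this bound up to a factor $1+o(1)$ \cite{BV}. It is natural to ask how close one can come on a prescribed group, and the simple groups are the basic case.

In 1989, Babai, Kantor and Lubotzky \cite{BKL} showed that every non-abelian finite simple group has at most seven generators giving diameter $O(\log|G|)$. Two generators suffice for the alternating and symmetric groups \cite{BHKLS}, and Kantor \cite{Kan} found cubic Cayley graphs of logarithmic diameter on $\PSL_n(q)$ for $n\geq 10$. Kassabov and Riley \cite{KR} proved such a bound for the standard generators of $\SL_n(\F_p)$. Logarithmic diameter also follows from the expanders of Kassabov, Lubotzky and Nikolov \cite{Kas,KLN,Lub}. These results give the order of magnitude, but not the constant.

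The best bound known to us for a family of simple groups is $(2+o(1))\log_{d-1}|G|$. It holds for the Ramanujan graphs on $\PSL_2(p)$ \cite{LPS}, for special values of $d$. In a Ramanujan graph almost all distances are $(1+o(1))\log_{d-1}|G|$ \cite{LP,Sar}. However, Sardari \cite{Sar} proved that some families from \cite{LPS} have diameter at least $\frac43\log_{d-1}|G|-O(1)$, so an optimal spectral gap does not give an optimal diameter. On numerical evidence, Sardari \cite{Sar} and Rivin and Sardari \cite{RS} conjectured that random generators of $\PSL_2(p)$ and $\SL_2(p)$ achieve the constant $1$. To our knowledge, the constant $1$ has not been proved for any family of simple groups, with any choice of generators. The recent solution of the asymptotic degree--diameter problem by Cames van Batenburg and Korsky \cite{CK} concerns a different regime, namely general graphs of fixed diameter and growing degree.

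Our approach comes from work on S-boxes. A permutation of a finite field in Carlitz form is a word in affine maps and the inverse function, and it agrees with a M\"obius transformation outside a set of poles \cite{ACMT,CMT}. Jeong, Koo and Kwon \cite{JKK} described the poles as truncated continued fractions and controlled their coincidences through the recurrence for the convergents. They used this to compute differential and boomerang uniformities of short words. We use the same description for long words, and in the opposite direction. We choose the poles first and then look for a short word which has them. However long the word is, its M\"obius part stays in a small group and can be removed at negligible cost.

In this paper, we prove that \eqref{moore} is asymptotically exact, for every $d\geq3$, for all finite simple groups whose rank tends to infinity. There is no condition on the field. In particular $A_n$ and $S_n$ have cubic Cayley graphs of diameter $(1+o(1))\,n\log_2n$, and $\PSL_n(q)$ has one of diameter $(1+o(1))\,n^2\log_2q$ as $n\to\infty$. Groups of bounded rank are not covered.

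The paper is organized as follows. Section 2 fixes notation and states the results that we quote. Section 3 gives the pole formula. In Section 4, we use convergents to reach every point of a projective line, and every nonzero vector of a plane, at almost optimal cost. Section 5 constructs the generators. Section 6 treats the alternating and symmetric groups, and Section 7 treats the classical groups. Section 8 deduces the statement for simple groups, and Section 9 concludes.

\section{Preliminaries}

Maps are composed from right to left. We fix $d\geq3$ and $0<\eps<1$. Constants in $O(\cdot)$ depend only on $d$, and constants in $O_\eps(\cdot)$ depend only on $d$ and $\eps$.

In the \emph{permutation case}, $G$ is $A_n$ or $S_n$. We let $I$ be the permuted set, $r=|I|=n$, and $G(J)=\Alt(J)$ for $J\subseteq I$.

In the \emph{classical case}, $G$ is $\SL(V)$, $\mathrm{Sp}(V)$, $\mathrm{SU}(V)$ or $\Omega(V)$, where $V$ is a vector space over $\F_q$. Thus $q$ is a square for $\mathrm{SU}(V)$. For $\Omega(V)$ with $q$ even, we assume that $\dim V$ is even. Write
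\[
V=V_*\oplus\bigoplus_{i\in I}V_i,\qquad r=|I|,\qquad V_J=\bigoplus_{i\in J}V_i .
\]
For $\SL(V)$, we take $V_i=\langle e_i\rangle$ and $V_*=0$. Otherwise the sum is orthogonal, $V_i=\langle e_i,f_i\rangle$ is a hyperbolic plane, and $V_*$ is anisotropic of dimension at most $2$. Let $G(J)$ consist of the elements of $G$ which preserve $V_J$ and fix all other summands pointwise. Define $G^*(J)$ in the same way with $V_J\oplus V_*$. The group $G(J)$ contains a copy $\SL(J)$ of $\SL_{|J|}(q)$, acting naturally on the $e_i$ and dually on the $f_i$. We regard $\Alt(J)$ as a subgroup of $\SL(J)$.

Put $\kappa=1$ for $\SL(V)$ and $\kappa=2$ for the other classical groups. By the order formulas, uniformly in $q$ as $r\to\infty$,
\begin{equation}\label{order}
\log|G|\sim\log|G/Z(G)|\sim\kappa r^2\log q .
\end{equation}
A single $V_i$ already realizes all values of the determinant, the spinor norm and the Dickson invariant. Hence the following holds.
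\begin{itemize}
\item[$(\dagger)$] For each $i$, every coset of $G$ in the full isometry group (in $\GL(V)$, if $G=\SL(V)$) contains an element which acts only on $V_i$.
\end{itemize}
In both cases, elements of $G(J)$ are said to be \emph{supported on} $J$. Elements with disjoint supports commute.

\begin{theorem}\label{quoted}
There are absolute constants $k_0$, $c$ and $0<\mu<1$ for which the following hold.
\begin{enumerate}[$(a)$]
\item {\rm\cite{KLN,Kas,Lub}} Every alternating or classical finite simple group has a symmetric generating set $\Sigma\ni1$ with $|\Sigma|\leq k_0$, whose averaging operator has norm at most $\mu$ in every unitary representation without nonzero invariant vectors.
\item {\rm\cite{LS}} If $\mathcal C\neq\{1\}$ is a conjugacy class of a non-abelian finite simple group $H$, then $\mathcal C^k=H$ for all $k\geq c\log|H|/\log|\mathcal C|$.
\item {\rm\cite{LOST}} Every element of a finite quasisimple group is a product of two commutators.
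\end{enumerate}
\end{theorem}

Taking the full preimage of $\Sigma$ and doubling $k_0$, we see that $(a)$ also holds for $\SL_2(Q)$, $Q\geq4$. Suppose that a group as in $(a)$ acts transitively on a set $\Delta$, and that $X,X'\subseteq\Delta$ have densities $\delta,\delta'$. Applying the $k$-th power of the averaging operator to the indicator function of $X$ gives
\begin{equation}\label{mix}
\Sigma^kX\cap X'=\emptyset\quad\Longrightarrow\quad\delta\delta'\leq\mu^{2k}.
\end{equation}
In particular, any point of $\Delta$ is carried to any other by $O(\log|\Delta|)$ elements of $\Sigma$.

We also use the Bruhat decomposition (see \cite[\S21]{Bor} and \cite[\S2.3]{GLS}). Order $I$. In the classical case $G=U\mathcal NU$, where $\mathcal N$ permutes the $V_i$ and preserves $V_*$, and $U$ is the product of the following root subgroups, taken in any fixed order.
\begin{enumerate}[--]
\item For $i<i'$, the group $X^-_{ii'}\leq\SL(I)$ of elementary matrices $e_{i'}\mapsto e_{i'}+xe_i$, $x\in\F_q$.
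\item If $\kappa=2$, the conjugate $X^+_{ii'}$ of $X^-_{ii'}$ under the isometry $\omega_{i'}:e_{i'}\mapsto f_{i'},\ f_{i'}\mapsto\pm e_{i'}$. The sign is minus only for $\mathrm{Sp}(V)$.
\item For each $i$, at most one subgroup of $G^*(\{i\})$.
\end{enumerate}

\section{Carlitz Form and Its Poles}

For a prime power $Q$, let $\PP=\F_Q\cup\{\infty\}$ and $\Gamma=\{g\in\GL_2(Q):\det g=\pm1\}$. The group $\Gamma$ acts on $\PP$ by M\"obius transformations. The point $\infty$ is the line through $v_0=(1,0)^T$.

\begin{lemma}[Pole formula]\label{pole}
Let $T_1,\dots,T_{N+1}$ and $\theta_1,\dots,\theta_N$ be elements of a group, and put $g_i=T_1\cdots T_i$. Then
\[
T_1\theta_1T_2\theta_2\cdots T_N\theta_NT_{N+1}=(g_1\theta_1g_1^{-1})\cdots(g_N\theta_Ng_N^{-1})\,g_{N+1}.
\]
\end{lemma}
\begin{proof}
One has $g_i^{-1}g_{i+1}=T_{i+1}$.
\end{proof}

The inverse function $x^{Q-2}$, extended to fix $\infty$, is the map $1/x$ composed with the transposition $(0\ \infty)$. With $\theta_i=(0\ \infty)$, the lemma is therefore the description used in \cite{JKK}: a Carlitz form is a M\"obius transformation, corrected at points given by its partial products.

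We shall take the $T_i$ in $\Gamma$ and use two other corrections. In Section 6, $\theta_i$ exchanges $\infty$ with an extra point fixed by $\Gamma$, and the $i$-th pole is the point $g_i(\infty)$. In Section 7, $\theta_i$ adds $v_0$ to one column of a matrix, and the $i$-th pole is the vector $g_iv_0$. In both cases the poles can be chosen successively. The length of the word then depends on how cheaply a given pole can be reached.

\section{Reaching a Prescribed Pole using Convergents}

\subsection{Programs and Their Cost}

Fix an alphabet $\mathcal A$ of $m=d-2$ letters with a map $x\mapsto\bar x$ satisfying $\bar{\bar x}=x$. Letters with $\bar x=x$ are allowed. Fix an integer $M\geq240$ so large that
\[
\lambda=\frac{d-1}{1+80/M}\qquad\text{satisfies}\qquad(1+\eps)\log\lambda>\log(d-1).
\]

\begin{definition}
An \emph{instruction} is a pair $\xi=(x,u)$ with $x\in\mathcal A$ and an integer \emph{offset} $0\leq u<M$. We put $\bar\xi=(\bar x,u)$. A \emph{program} is a sequence $w=\xi_1\cdots\xi_\ell$ of instructions. It is \emph{reduced} if $\xi_{i+1}\neq\bar\xi_i$ for all $i$. If $\xi_i$ has offset $u_i$, then $\cost(w)=\ell+\sum_{i<\ell}|u_{i+1}-u_i|$.
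\end{definition}

\begin{lemma}\label{count}
For every integer $R\geq1$, at least $\lambda^{R-M}/M$ reduced programs have cost at most $R$.
\end{lemma}
\begin{proof}
Let $N_R(u)$ count the reduced programs of cost at most $R$ which begin with a given instruction of offset $u$. By induction this number does not depend on the letter, and
\[
N_R(u)=1+(m-1)N_{R-1}(u)+m\sum_{0\leq v<M,\ v\neq u}N_{R-1-|u-v|}(v)\qquad(R\geq1).
\]
Put $f(u)=(u+1)(M-u)$. Then $M\leq f(u)\leq M^2$ for $0\leq u<M$, and $f\leq0$ at all other integers. It suffices to prove $N_R(u)\geq M^{-2}\lambda^{R-M}f(u)$. This is clear for $1\leq R\leq M$.

For $R>M$, all subscripts in the recurrence are positive. Put $y=1/\lambda$. By induction, and since extending the sum to all integers $v\neq u$ only adds nonpositive terms, it is enough to show that
\[
y(m-1)f(u)+my\sum_{k\geq1}y^k\big(f(u+k)+f(u-k)\big)\geq f(u).
\]
We have $f(u+k)+f(u-k)=2f(u)-2k^2$. Also $1/(m+1)\leq y\leq2/3$ and $my\leq4/3$. Hence $\sum y^k\geq1/m$ and $\sum k^2y^k\leq30$. So the left side is at least
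\[
y(m+1)f(u)-80=(1+80/M)f(u)-80\geq f(u).\qedhere
\]
\end{proof}

From now on $Q$ is large in terms of $d$ and $\eps$, and $R=M+\lceil\log_\lambda(MQ)\rceil$. Thus there are at least $Q$ reduced programs of cost at most $R$, and
\begin{equation}\label{R}
R\leq(1+\eps)\log_{d-1}Q .
\end{equation}

\subsection{Coincidences of Convergents}

Choose distinct labels $c_\xi\in\F_Q$ for the instructions. For $t\in\F_Q^*$ define
\[
B_\xi=\frac1t\begin{pmatrix}c_\xi&t^2-c_\xi c_{\bar\xi}\\1&-c_{\bar\xi}\end{pmatrix},
\qquad\text{so that}\qquad B_\xi(x)=c_\xi+\frac{t^2}{x-c_{\bar\xi}} .
\]
One checks that $\det B_\xi=-1$ and $B_{\bar\xi}=B_\xi^{-1}$. For $w=\xi_1\cdots\xi_\ell$, put $B_w=B_{\xi_1}\cdots B_{\xi_\ell}\in\Gamma$. Then $B_w(\infty)$ is a continued fraction with partial quotients $z_1=c_{\xi_1}$ and $z_i=c_{\xi_i}-c_{\bar\xi_{i-1}}$ for $i\geq 2$.

The next proof uses the recurrence for the convergents, as in \cite{JKK}. Bounding the number of bad parameters by the degree of a polynomial follows \cite{GHSSV}.

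\begin{lemma}\label{conv}
There are $t\in\F_Q^*$ and a set $\mathcal W$ of programs of cost at most $R$ such that the points $B_w(\infty)$, $w\in\mathcal W$, are distinct, and $Q/(2R+1)\leq|\mathcal W|\leq Q$.
\end{lemma}
\begin{proof}
Let $w$ be a reduced program with $\ell\geq1$ instructions. Then
\[
t^\ell B_w=\begin{pmatrix}z_1&t^2\\1&0\end{pmatrix}\cdots\begin{pmatrix}z_\ell&t^2\\1&0\end{pmatrix}\begin{pmatrix}1&-c_{\bar\xi_\ell}\\0&1\end{pmatrix}.
\]
The lower left entry is the denominator $\alpha_\ell$ of the last convergent, where
\[
\alpha_0=0,\qquad\alpha_1=1,\qquad\alpha_i=z_i\alpha_{i-1}+t^2\alpha_{i-2}.
\]
As a polynomial in $t$, it has degree less than $\ell$ and constant term $z_2\cdots z_\ell$. This term is nonzero because $w$ is reduced. Hence $B_w(\infty)=\infty$ for fewer than $\ell$ values of $t$.

Take $Q$ distinct reduced programs of cost at most $R$. For two of them, $w\neq\tilde w$, cancelling the common prefix gives $B_{\tilde w}^{-1}B_w=B_{w''}$, where $w''$ is reduced and has between $1$ and $2R$ instructions. So $B_w(\infty)=B_{\tilde w}(\infty)$ for at most $2R$ values of $t$. Averaging over $t$, we find a value for which at most $Q(2R+1)$ ordered pairs coincide, including the pairs $w=\tilde w$. By Cauchy--Schwarz, $B_w(\infty)$ then takes at least $Q/(2R+1)$ values. Keep one program for each value.
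\end{proof}

We fix this $t$ and this $\mathcal W$. Two poles together reach many vectors of the plane.

\begin{lemma}\label{plane}
For some $g_0\in\SL_2(Q)$, the vector $B_w(v_0+g_0B_{w'}v_0)$ takes at least $|\mathcal W|^2/5$ values as $w,w'$ range over $\mathcal W$.
\end{lemma}
\begin{proof}
Choose $g_0$ uniformly at random. Consider two different pairs $(w,w')$ and $(\tilde w,\tilde w')$. Put $E=B_{\tilde w}^{-1}B_w$, $y=B_{w'}v_0$ and $\tilde y=B_{\tilde w'}v_0$. The two pairs give the same vector exactly when
\[
g_0\tilde y=E(v_0+g_0y)-v_0 .
\]
If $w'\neq\tilde w'$, then $\det(y,\tilde y)\neq0$. The vector $x=g_0y$ must satisfy $\det(x,E(v_0+x)-v_0)=\det(y,\tilde y)$. This equation has degree at most $2$ and fails at $x=0$, so it has at most $2Q$ solutions. Each solution determines $g_0y$ and $g_0\tilde y$, and hence $g_0$. The probability is therefore at most $2/(Q^2-1)$.

If $w'=\tilde w'$, then $w\neq\tilde w$, so $E\neq1$, and $v_0+g_0y\in\ker(E-1)$. This has probability at most $Q/(Q^2-1)$.

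With $N=|\mathcal W|\leq Q$, the expected number of coinciding ordered pairs, including equal ones, is at most $N^2+(2N^4+QN^3)/(Q^2-1)\leq5N^2$. Apply Cauchy--Schwarz.
\end{proof}

\subsection{Reaching Every Pole}

Let $\Sigma$ be the generating set of $\SL_2(Q)$ from Theorem \ref{quoted}. Put
\[
\eta=\eps/M,\qquad k_1=\lceil\eta\log Q\rceil,\qquad\nu=\left\lceil\frac{3}{\eta\log(1/\mu)}\right\rceil .
\]
Note that $\nu$ does not depend on $Q$.

\begin{prop}\label{cover}
There are $g_1,\dots,g_\nu\in\SL_2(Q)$ such that $\mathcal U=\bigcup_{i=1}^{\nu}g_i\Sigma^{k_1}$ has the following properties.
\begin{enumerate}[$(a)$]
\item Every point of $\PP$ equals $\sigma B_w(\infty)$ for some $\sigma\in\mathcal U$ and $w\in\mathcal W$.
\item Every nonzero $v\in\F_Q^2$ equals $\sigma B_w(v_0+g_0B_{w'}v_0)$ for some $\sigma\in\mathcal U$ and $w,w'\in\mathcal W$.
\end{enumerate}
\end{prop}
\begin{proof}
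The group $\SL_2(Q)$ is transitive on $\PP$ and on $\F_Q^2\setminus\{0\}$. In each of these sets, Lemma \ref{conv} or Lemma \ref{plane} gives a subset $X$ of density at least $(\log Q)^{-3}$. By \eqref{mix}, the complement of $\Sigma^{k_1}X$ has density at most $(\log Q)^3\mu^{2k_1}\leq Q^{-\eta\log(1/\mu)}$. Choose the $g_i$ independently and uniformly. A given point lies outside $\mathcal UX$ with probability at most $Q^{-3}$, and the two sets together have at most $2Q^2$ points.
\end{proof}

\section{Construction of the Generators}

\subsection{Rows}

We first fix the remaining parameters. Let $c_0$ be the absolute constant of Lemma \ref{invol} below, and put
\[
\ell_0=3k_0+\nu+6,\qquad u_k=4^kM\quad(1\leq k\leq4c_0\ell_0),\qquad L=u_{4c_0\ell_0}+M,\qquad K_0=\lceil ML/\eps\rceil .
\]
These depend only on $d$ and $\eps$. From now on $r$ is large in terms of $d$ and $\eps$.

In the permutation case, let $Q$ be the largest power of $2$ with $(Q+4)K_0\leq r$, and put $s=Q+4$. In the classical case, put $s=4\lfloor r/(4K_0)\rfloor$ and $Q=q^{s/2}$. In both cases $4\mid s$, the number $K=\lfloor r/s\rfloor$ lies in $[K_0,2K_0]$, and $s$ and $Q$ tend to infinity with $r$.

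Identify $I$ with the interval of $r$ integers starting at $-Ls$. Its \emph{rows} are the sets $I_j=\{js,\dots,js+s-1\}\cap I$. There are $K$ full rows, possibly followed by one partial row. The rows $I_j$ with $-L\leq j<L$ and $j\neq0$ are the \emph{scratch rows}, and $Y$ denotes their union. The other full rows, which include $I_0$ and $I_L$, are the \emph{data rows}. Put $C=I_0\cup I_1\cup I_2$ and $H=G(C)$. The group $H$ is quasisimple.

We embed $\Gamma$ in $G(I_0)$ as follows. In the permutation case, identify $I_0$ with $\PP\cup\{*,\zeta,\zeta'\}$ and let $\Gamma=\SL_2(Q)$ fix the three extra points. This group is perfect, so it acts by even permutations. In the classical case, identify $\langle e_i:i\in I_0\rangle$ with $\F_Q^2$. The $\F_q$-determinant of an element of $\Gamma$ is $(\pm1)^{s/2}=1$, so $\Gamma\leq\SL(I_0)$.

\begin{lemma}\label{invol}
There is an absolute constant $c_0$ such that every $h\in H$ can be written as $[x_1,y_1][x_2,y_2]$, where each $x_i$ and each $y_i$ is a product of $c_0$ involutions of $H$.
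\end{lemma}
\begin{proof}
The exchange of the rows $I_0$ and $I_1$ is an involution of $H$, because $s$ is even. Its conjugates under $\Alt(I_0)$ in the permutation case, and under $\SL(I_0)$ in the classical case, are pairwise distinct. So its class in $H/Z(H)$ has at least $|H|^{c'}$ elements for an absolute $c'>0$. Apply Theorem \ref{quoted}$(b)$ and $(c)$, and note that commutators are unchanged by central factors.
\end{proof}

\subsection{The Generating Set}

Let $a_0$ be an even permutation of $I$ with $a_0(i)=i+s$ whenever $i+s\in I$. Let $J_0$ consist of the two largest indices. We define an element $\tau\in G$.
\begin{enumerate}[--]
\item If $G=S_n$, then $\tau$ is the transposition of $J_0$.
\item If $G$ is classical and $V_*\neq0$, then $\tau\in G^*(J_0)$ satisfies $\tau V_*\subseteq V_{J_0}$. It exists by Witt's theorem and $(\dagger)$, since $V_*$ embeds isometrically in a sum of two hyperbolic planes.
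\item Otherwise $\tau=1$.
\end{enumerate}
Our first generator is $a=a_0\tau$. If $J$ and $J+s$ lie in $I$, then $J\cap J_0=\emptyset$. So conjugation by $a$ simply translates $G(J)$ to $G(J+s)$.

Next we make a list $h_1,\dots,h_{\ell_0}$ of elements of $H$, padded with identities. It consists of the following, in this order.
\begin{enumerate}[(i)]
\item The sets $\Sigma$ of Theorem \ref{quoted}$(a)$ for $\SL_2(Q)$ and for $\Alt(C)$, and lifts of the one for $H/Z(H)$.
\item The elements $g_0,g_1,\dots,g_\nu$ of Section 4.
\item The exchange of $I_0$ and $I_1$, and at most four \emph{auxiliary elements}, named in Sections 6 and 7.
\end{enumerate}
Lemma \ref{invol} expresses $h_i$ through $4c_0$ involutions. Number them $\iota_k$, $4c_0(i-1)<k\leq4c_0i$. Fix a letter $b\in\mathcal A$, and for $x\in\mathcal A$ define
\[
\hat x=D_x\prod_{u=0}^{M-1}a^uB_{(x,u)}a^{-u},\qquad
D_x=\begin{cases}\prod_ka^{u_k}\iota_ka^{-u_k}&\text{if }x\in\{b,\bar b\},\\1&\text{otherwise.}\end{cases}
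\]
The factors have disjoint supports in the rows $I_0,\dots,I_{L-1}$, and $D_x^2=1$. Hence $\hat{\bar x}=\hat x^{-1}$. We take
\[
S=\{a,a^{-1}\}\cup\{\hat x:x\in\mathcal A\},
\]
and write $\|g\|$ for the word length of $g$ with respect to $S$.

The next lemma recovers the listed elements from $S$. It uses commutators of sparsely supported translates, a device due to B.~H.~Neumann and H.~Neumann \cite{NN}.

\begin{lemma}\label{isolate}
The listed elements in {\rm(i)} have length $O(M)$. All listed elements have length $O_\eps(1)$.
\end{lemma}
\begin{proof}
Put $u_0=0$. For $k\geq1$ we have $a^{-u_k}\hat ba^{u_k}=\iota_k\rho_k$, where $\rho_k$ is supported on rows with numbers in
\[
\bigcup_{i\neq k}\big(u_i-u_k+[0,M)\big).
\]
These rows avoid $C$. All $u_i$ are multiples of $M$. So if the sets for $k\neq l$ meet, then $u_i+u_l=u_j+u_k$ for some $i\neq k$ and $j\neq l$. This contradicts the uniqueness of expansions in base $4$. Thus the $\rho_k$ commute with $H$ and with each other.

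Consequently, replacing each $\iota_k$ by $\iota_k\rho_k$ in the expression for $h_i$ does not change the two commutators. This gives $\|h_i\|\leq8c_0(2u_{4c_0i}+1)$. The elements in (i) have $i\leq3k_0$.
\end{proof}

\begin{lemma}\label{perm}
\hfill
\begin{enumerate}[$(a)$]
\item If $J\subseteq I$ is an interval with $|J|\leq2s$, then conjugation by some $a^j$ with $|j|\leq K$ translates $G(J)$ into $H$.
\item Every permutation of the full rows, preserving the order within rows, has length $O_\eps(1)$.
\item Every element of $\Alt(I)$ has length $O_\eps(s\log s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $(a)$, translate the least element of $J$ into $I_0$. For $(b)$, use the translates of the exchange of $I_0$ and $I_1$.

For $(c)$, elements of $\Alt(C)$ have length $O(Ms\log s)$ by \eqref{mix} and Lemma \ref{isolate}. By $(a)$, it suffices to sort $I$ with $O(K^2)$ even permutations, each supported on two consecutive rows. Sweep through the consecutive pairs of rows, pushing the points destined for the last row into the later row of each pair. At the final step put them in their proper places. Each step can be made even by a transposition in the earlier row. Repeat with the remaining rows until two are left. The last permutation is then automatically even.
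\end{proof}

\subsection{M\"obius Elements}

We call an element of $\Gamma\times G(Y)$ a \emph{M\"obius element}, and we call its component in $\Gamma$ its \emph{frame}.

\begin{prop}\label{mob}
\hfill
\begin{enumerate}[$(a)$]
\item For every $p\in\PP$, there is a M\"obius element of length at most $(1+O(\eps))\log_{d-1}Q$ whose frame maps $\infty$ to $p$.
\item For every nonzero $v\in\F_Q^2$, there are two M\"obius elements of total length at most $(2+O(\eps))\log_{d-1}Q$ whose frames $g,g'$ satisfy $v=g(v_0+g'v_0)$.
\item Every element of $\Gamma$ is the frame of a M\"obius element of length $O_\eps(\log Q)$.
\end{enumerate}
\end{prop}
\begin{proof}
For an instruction $(x,u)$, the element $a^{-u}\hat xa^u$ is a M\"obius element with frame $B_{(x,u)}$. Multiply these elements along a program $w$ and combine adjacent powers of $a$. The result has frame $B_w$ and length at most $\cost(w)+2M$.

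By Lemma \ref{isolate}, $\|g_0\|=O_\eps(1)$, and each $\sigma\in\mathcal U$ has length $O(Mk_1)+O_\eps(1)=O(\eps\log Q)$. Now $(a)$ and $(b)$ follow from \eqref{R} and Proposition \ref{cover}. For $(c)$, use at most one instruction to correct the determinant, and then $O(\log Q)$ elements of $\Sigma$.
\end{proof}

\section{Diameter of Alternating and Symmetric Groups}

\begin{theorem}\label{thmA}
Let $d\geq3$ and $\eps>0$. If $n$ is sufficiently large and $G$ is $A_n$ or $S_n$, then $G$ has a symmetric generating set $S$ with $|S|\leq d$ and $\diam(G,S)\leq(1+\eps)\log_{d-1}|G|$.
\end{theorem}

\begin{remark}
The proof is given at the end of this section. Almost all of the length is spent on permuting the data rows internally, with one pole for each point. The other steps are done less efficiently, but they contribute only a fraction $O(\eps)$.
\end{remark}

Every full row is identified with $\PP\cup\{*,\zeta,\zeta'\}$ by translation. Enumerate $\PP=\{p_0,\dots,p_Q\}$. The auxiliary elements are the even permutations
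\[
\theta=(\infty\ *)(\zeta\ \zeta'),\qquad\beta=(p_0\ p_1)(\zeta\ \zeta'),\qquad\gamma=(p_0\ p_1\ \cdots\ p_Q)
\]
of $I_0$, and a $3$-cycle on the copies of $p_0$ in $I_0$, $I_1$ and $I_2$.

\begin{lemma}\label{row}
For every permutation $\sigma$ of $\PP$, there is an element of $G(I_0\cup Y)$ which acts on $\PP\subset I_0$ as $\sigma$ and has length at most $(1+O(\eps))\,Q\log_{d-1}Q$.
\end{lemma}
\begin{proof}
We ignore the action on $\zeta$ and $\zeta'$. First we merge the cycles of $\sigma$. For $i=0,\dots,Q-1$ in turn, multiply the current permutation on the right by $(p_i\ p_{i+1})$ if these two points lie in different cycles. The result $\sigma\rho$ is a single cycle $(x_0\ x_1\ \cdots\ x_Q)$. The factor $\rho$ is a product of some of the elements $\gamma^i\beta\gamma^{-i}$, in increasing order of $i$. The powers of $\gamma$ telescope, so $\|\rho\|=O_\eps(Q)$.

Next, we have
\[
(x_0\ x_1\ \cdots\ x_Q)=(x_0\ *)(x_Q\ *)\cdots(x_1\ *)(x_0\ *).
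\]
Write the right side as $(y_1\ *)\cdots(y_N\ *)$, with $N=Q+2$. By Proposition \ref{mob}$(a)$, we can choose M\"obius elements $T_1,\dots,T_N$ successively so that the frame of $T_1\cdots T_i$ maps $\infty$ to $y_i$. By Proposition \ref{mob}$(c)$, choose $T_{N+1}$ so that $T_1\cdots T_{N+1}$ has trivial frame. Lemma \ref{pole} shows that $T_1\theta\cdots T_N\theta T_{N+1}$ acts on $\PP$ as $\sigma\rho$. Multiply by $\rho^{-1}$. The total length is at most $(Q+2)(1+O(\eps))\log_{d-1}Q+O_\eps(Q)$.
\end{proof}

\begin{lemma}\label{three}
Every $3$-cycle of $I$ has length $O(M\log s)$.
\end{lemma}
\begin{proof}
Apply \eqref{mix} to the action of $\Alt(C)$ on ordered triples of distinct points. Every $3$-cycle of $C$ is then conjugate to the listed one by an element of length $O(M\log s)$. By Lemma \ref{perm}$(a)$ and $(b)$, the required bound holds for $3$-cycles contained in full rows, and for those contained in an interval of size at most $2s$. Fix two points $y,y'$ of the last full row. Every $3$-cycle containing $y$ and $y'$ is of one of these two kinds, and any $3$-cycle is a product of $O(1)$ such cycles.
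\end{proof}

\noindent{\bf Proof of Theorem \ref{thmA}.}
If $G=S_n$, then $a$ is odd. So it suffices to bound the length of an even permutation $\pi$.

The copies of $\PP$ in the data rows form a grid, whose columns are indexed by $\PP$. Only $O(Ls)$ points of $I$ lie outside the grid. Hence some permutation $\pi'$ of the grid agrees with $\pi$ on all but $O(Ls)$ points.

We use the standard three-stage routing $\pi'=\pi_1\pi_2\pi_3$, where $\pi_1$ and $\pi_3$ preserve each column and $\pi_2$ preserves each row. To obtain it, join the column of each point to the column of its image. This gives a regular bipartite multigraph. By K\"onig's theorem it splits into perfect matchings, and we assign one matching to each data row.

After changing $\pi_1$ and $\pi_3$ at $O(s)$ points, we may assume that they are even on every column. By Lemma \ref{perm}$(b)$, every even permutation of the column $p_0$ has length $O_\eps(1)$. So does the element which acts as $\gamma$ on every data row. Conjugating by its successive powers, which telescope, gives $\|\pi_1\|,\|\pi_3\|=O_\eps(s)$.

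For each data row $I_j$, apply Lemma \ref{row} and conjugate by the exchange of $I_0$ and $I_j$. The resulting elements are supported on $I_j\cup Y$, and their product acts on the grid as $\pi_2$. Its length is at most $(1+O(\eps))\,n\log_{d-1}n$.

We have found an even permutation which agrees with $\pi$ on all but $O(Ls)$ points. The remaining factor is a product of $O(Ls)$ three-cycles. By Lemma \ref{three}, its length is
\[
O(MLs\log s)=O(ML/K)\,n\log n=O(\eps)\,n\log n .
\]
Since $\log|G|\sim n\log n$, we get $\|\pi\|\leq(1+O(\eps))\log_{d-1}|G|$. Rescaling $\eps$ completes the proof. \qed

\section{Diameter of Classical Groups}

\begin{theorem}\label{thmC}
Let $d\geq3$ and $\eps>0$. There is $r_0=r_0(d,\eps)$ such that every classical group $G$ as in Section 2 with $r\geq r_0$ has a symmetric generating set $S$ with $|S|\leq d$ and $\diam(G,S)\leq(1+\eps)\log_{d-1}|G|$.
\end{theorem}

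\begin{remark}
The bound $r_0$ does not depend on $q$. The proof is given at the end of this section. We divide the two unipotent factors of the Bruhat decomposition into $s\times s$ blocks, and write almost every block with two poles for each column.
\end{remark}

Put $W=\langle e_i:i\in I_0\rangle=\F_Q^2$ and $W'=\langle e_i:i\in I_L\rangle$. Let $e'_1,\dots,e'_s$ be the given basis of $W'$, with dual basis $\phi_1,\dots,\phi_s$. For an $\F_q$-linear map $A:W'\to W$, let $x_A=1+A\in\SL(I_0\cup I_L)$. Then $x_Ax_{A'}=x_{A+A'}$. If $T$ is a M\"obius element with frame $g$, then $Tx_AT^{-1}=x_{gA}$.

We use the following three elements.
\begin{enumerate}[--]
\item The transvection $\theta=x_{v_0\otimes\phi_1}$.
\item The element $\gamma\in\SL(I_L)$ with $\gamma e'_i=e'_{i+1}$ for $i<s$ and $\gamma e'_s=-e'_1$.
\item If $\kappa=2$, the product $\omega=\prod_{i\in I_L}\omega_i$. It lies in $G(I_L)$ because $s$ is even.
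\end{enumerate}
The auxiliary elements are their conjugates under the exchange of $I_1$ and $I_L$. By Lemmas \ref{isolate} and \ref{perm}$(b)$, the elements $\theta$, $\gamma$ and $\omega$ have length $O_\eps(1)$.

\subsection{Blocks between Data Rows}

For data rows $I_j$ and $I_{j'}$ with $j<j'$, and a fixed sign, we call the product of the groups $X^\pm_{ii'}$ over $i\in I_j$, $i'\in I_{j'}$ a \emph{good block}. There are at most $\kappa K^2/2$ good blocks.

\begin{lemma}\label{block}
If $x$ lies in a good block, then the coset $xG(Y)$ contains an element of length at most $(1+O(\eps))\,s^2\log_{d-1}q$.
\end{lemma}
\begin{proof}
Every good block is conjugate to the group of all $x_A$ by a permutation of the data rows, combined if necessary with $\omega$. The conjugating element has length $O_\eps(1)$ and commutes with $G(Y)$. So we may assume that $x=x_A$, with $A=\sum_iv_i\otimes\phi_i$.

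Put $\theta_i=\gamma^{i-1}\theta\gamma^{1-i}=x_{v_0\otimes\phi_i}$. We build a word by treating $i=1,\dots,s$ in turn. Let $f\in\Gamma$ be the product of the frames used so far. If $v_i=0$, we append nothing. Otherwise Proposition \ref{mob}$(b)$ gives M\"obius elements $T_i,T'_i$ whose frames satisfy $f^{-1}v_i=g(v_0+g'v_0)$, and we append $T_i\theta_iT'_i\theta_i$. The two new poles are $fgv_0$ and $fgg'v_0$, and their sum is $v_i$. Thus their contribution in Lemma \ref{pole} is $x_{v_i\otimes\phi_i}$. At the end, Proposition \ref{mob}$(c)$ makes the total frame trivial. The word then lies in $x_AG(Y)$.

Since $\gamma$ commutes with M\"obius elements, the $i$-th segment equals $\gamma^{i-1}(T_i\theta T'_i\theta)\gamma^{1-i}$, and the powers of $\gamma$ telescope. The length is therefore at most
\[
s\,(2+O(\eps))\log_{d-1}Q+O_\eps(s+\log Q).
\]
Finally, $2\log Q=s\log q$.
\end{proof}

\subsection{Local Elements}

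We call an element \emph{local} if it lies in $G^*(J)$ for some $J\subseteq I$ with $|J|\leq2s$.

\begin{lemma}\label{local}
Every local element has length $O(Ms^2\log q)$.
\end{lemma}
\begin{proof}
By \eqref{mix}, every element of $H$ is, modulo $Z(H)$, a product of $O(\log|H|)=O(s^2\log q)$ of the lifts listed in (i). Theorem \ref{quoted}$(c)$ removes the central ambiguity. So the bound holds on $H$, by Lemma \ref{isolate}.

Let $x\in G^*(J)$ with $|J|\leq 2s$. After conjugating by an even permutation, we may assume that $J\cap J_0=\emptyset$. Then $\tau x\tau^{-1}\in G(J\cup J_0)$, and another even permutation conjugates this element into $H$. By Lemma \ref{perm}$(c)$, these permutations and $\tau=a_0^{-1}a$ have length $O_\eps(s\log s)$. This is at most $s^2$ for large $r$.
\end{proof}

\begin{lemma}\label{monomial}
Every element of $\mathcal N$ is a product of an even permutation and $O(K)$ local elements.
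\end{lemma}
\begin{proof}
After multiplying by an even permutation, and if necessary by a signed transposition in $\SL(I)$, we may assume that the element preserves every $V_i$. Fix $i_0\in I$. For each row $I_j$, by $(\dagger)$, some element of $G(I_j\cup\{i_0\})$ preserves $V_{i_0}$ and agrees with our element on $V_{I_j\setminus\{i_0\}}$. Dividing by these elements leaves an element of $G^*(\{i_0\})$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmC}.}
Write a given element of $G$ as $u\,\mathfrak n\,u'$ with $u,u'\in U$ and $\mathfrak n\in\mathcal N$. Order the root subgroups so that the good blocks come first, one block after another. Group the remaining root subgroups according to the row or pair of rows which they involve. Each such group involves a single row, a scratch row or the partial row, so there are $O(LK)$ groups. Thus $u=u_1u_2$, where $u_1$ is a product of at most $\kappa K^2/2$ elements of good blocks and $u_2$ is a product of $O(LK)$ local elements.

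Good blocks commute with $G(Y)$. By Lemma \ref{block}, there is $y\in G(Y)$ with
\[
\|u_1y\|\leq\frac{\kappa K^2}{2}(1+O(\eps))\,s^2\log_{d-1}q\leq\frac\kappa2(1+O(\eps))\,r^2\log_{d-1}q .
\]
The group $G(Y)$ is itself a classical group on fewer than $2L$ rows. Its Bruhat decomposition and the proof of Lemma \ref{monomial} write $y^{-1}$ as a product of an even permutation and $O(L^2)$ local elements.

Treat $u'$ in the same way, and apply Lemma \ref{monomial} to $\mathfrak n$. Apart from the two main terms, we have used three even permutations and $O(LK)$ local elements. By Lemmas \ref{perm}$(c)$ and \ref{local}, their total length is
\[
O(MLKs^2\log q)=O(ML/K)\,r^2\log q=O(\eps)\,r^2\log q .
\]
Hence $\|u\,\mathfrak n\,u'\|\leq(1+O(\eps))\,\kappa r^2\log_{d-1}q$. Now use \eqref{order} and rescale $\eps$. \qed

\section{Application to Finite Simple Groups}

By the rank of $A_n$ we mean $n$, and by the rank of a group of Lie type we mean its Lie rank. Let $D_d(G)$ be the least diameter of a Cayley graph of degree $d$ on $G$.

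\begin{corollary}\label{main}
Fix $d\geq3$. If $G$ runs through any sequence of finite simple groups whose rank tends to infinity, then
\[
\frac{D_d(G)}{\log_{d-1}|G|}\longrightarrow1 .
\]
The same holds for the symmetric groups $S_n$ as $n\to\infty$.
\end{corollary}
\begin{proof}
The lower bound is \eqref{moore}. A simple group of large rank is alternating, or is the central quotient of one of the classical groups of Section 2. Here we use $\Omega_{2r+1}(q)\cong\mathrm{Sp}_{2r}(q)$ for even $q$. Passing to a quotient does not increase the diameter, so the upper bound follows from Theorems \ref{thmA} and \ref{thmC} and from \eqref{order}.

It remains to check that the degree is exactly $d$. With fewer than $d$ non-identity generators, the diameter would be at least $\log_{d-2}|G|-O(1)$ if $d\geq4$, and at least $|G|/2-1$ if $d=3$. For small $\eps$, this contradicts the upper bound.
\end{proof}

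\begin{remark}
The map $x\mapsto\bar x$ on $\mathcal A$ was arbitrary. So for any $k\geq1$ and $l\geq0$ with $d=2k+l\geq3$, the set $S$ can be chosen to consist of $k$ inverse pairs and $l$ involutions. In particular, two generators give diameter $(1+o(1))\log_3|G|$, and two generators of which one is an involution give $(1+o(1))\log_2|G|$.
\end{remark}

\section{Conclusion}

We determined the best constant in the theorem of Babai, Kantor and Lubotzky for all finite simple groups of large rank and in every degree $d\geq3$. The main step was to treat a long word as a M\"obius transformation corrected at its poles, and to reach each required pole with a continued fraction of almost optimal cost.

Our generators are specially constructed, and we made no attempt to optimize the rank threshold. The construction needs many rows, so it does not apply in bounded rank. The corresponding question for $\PSL_2(p)$, and the conjecture of Sardari and Rivin on random generators, are not settled by this method. It would also be interesting to determine the size of the error term in Corollary \ref{main}.

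\end{document}
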